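\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{defi}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\e}{\varepsilon}

\title{A Margulis Lemma and Finiteness Theorems\\ in Non-Positive Curvature under an Entropy Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a compact, locally CAT(0) space of dimension at most $n$ and entropy at most $H$, we show that the loops of length at most $\e_n/H$ based at any point generate a virtually abelian subgroup of the fundamental group. The constant $\e_n>0$ depends on the dimension alone. No lower curvature bound, packing constant, hyperbolicity constant or diameter is involved. We deduce that, for $n\ge 4$, the closed negatively curved $n$-manifolds with $\Ent^n\cdot\Vol\le V$ fall into finitely many homeomorphism types, and into finitely many diffeomorphism types if $n\ge 5$. Thus Gromov's finiteness theorem for bounded volume survives when the lower curvature bound is replaced by an upper bound on the entropy.
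\end{abstract}

\tableofcontents

\section{Introduction and definitions}

In negative curvature, volume controls topology. This was discovered by Wang \cite{Wa} for locally symmetric spaces, and extended to variable curvature by Gromov \cite{Gr}:

\begin{theorem}\label{gromov}
For $n\ge4$ and $V>0$, the closed $n$-manifolds with sectional curvature $-1\le K<0$ and volume at most $V$ fall into finitely many topological types.
\end{theorem}

Since the diameter is not bounded in advance, the proof needs a description of the thin parts of the manifold. This is provided by the Margulis lemma \cite{BGS}: if $M$ is closed and $-1\le K\le 0$, the loops at a point which are shorter than a dimensional constant generate a virtually abelian group.

Besson, Courtois, Gallot and Sambusetti \cite{BCGS1,BCGS2} proposed to replace the lower curvature bound, in statements of this kind, by an upper bound on the following asymptotic invariant.

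\begin{defi}
Let $\Gamma$ act by isometries on a metric space $X$. We set
$$\Sigma_R(x):=\{\gamma\in\Gamma: d(x,\gamma x)\le R\}$$
and write $\Gamma_R(x)$ for the subgroup generated by $\Sigma_R(x)$. The action is \emph{proper} if all the sets $\Sigma_R(x)$ are finite. Its \emph{entropy}, which is independent of $x$, is then
$$\Ent(X,\Gamma):=\liminf_{R\to+\infty}\frac1R\ln\#\Sigma_R(x).$$
\end{defi}

For a closed Riemannian manifold $M$, the number $\Ent(M):=\Ent(\widetilde M,\pi_1(M))$ is the usual volume entropy. It is at most $n-1$ when $K\ge-1$.

It is proved in \cite{BCGS2} that only finitely many torsion-free groups act properly on $\delta$-hyperbolic spaces with entropy at most $H$ and quotient of diameter at most $D$. The diameter bound is essential to that method. It rests on a Bishop--Gromov inequality (\cite{BCGS1}, Theorem 5.1) which holds for radii larger than $10(D+\delta)$, that is, at scales where the space looks homogeneous. So it gives no uniform information on spaces of large diameter, and does not reach Theorem \ref{gromov}. Finding wide classes of actions with a uniform Margulis constant is Problem ${\rm M}_1$ of \cite{BCGS1}, Section 2.

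Our first main result says that in non-positive curvature the entropy and the dimension suffice. The \emph{dimension} of a CAT(0) space is the supremum of the topological dimensions of its compact subsets \cite{Kl}.

\begin{defi}
An action of $\Gamma$ on a complete CAT(0) space $X$ is \emph{admissible} if it is proper, every element acts as a semisimple isometry, and $\inf\{d(x,\gamma x):x\in X,\ \gamma\neq1\}>0$.
\end{defi}

The last condition implies that $\Gamma$ is torsion-free. It is purely qualitative: the value of the infimum enters none of our estimates. The fundamental group of any compact, connected, locally CAT(0) length space acts admissibly on the universal cover.

\begin{theorem}\label{intro:margulis}
For every $n\ge1$ there is a constant $\e_n>0$ with the following property. Let $\Gamma$ act admissibly on a complete CAT(0) space $X$ of dimension at most $n$, and let $H>0$ satisfy $\Ent(X,\Gamma)\le H$. Then $\Gamma_{\e_n/H}(x)$ is virtually abelian for every $x\in X$.
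\end{theorem}

The space need not be locally compact, geodesically complete or Gromov-hyperbolic, and the action need not be cocompact. The constant $\e_n$ is computable. To our knowledge the statement is new already for closed negatively curved manifolds. It leads to our second main result, which contains Theorem \ref{gromov}.

\begin{theorem}\label{intro:finiteness}
Given $n\ge4$ and $V>0$, there are constants $D,i_0>0$ with the following property. Let $M$ be a closed connected Riemannian $n$-manifold with $K\le0$ whose fundamental group is Gromov-hyperbolic; for instance, let $K<0$. If $\Ent(M)^n\,\Vol(M)\le V$, then
$$\diam(M)\le \frac{D}{\Ent(M)}\qquad\text{and}\qquad \inj(M)\ge\frac{i_0}{\Ent(M)}\,.$$
These manifolds fall into finitely many homeomorphism types, and into finitely many diffeomorphism types if $n\ge5$.
\end{theorem}

No bound on the hyperbolicity constant is assumed, and the diameter bound is now a conclusion.

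Both theorems come from a statement about arbitrary finite sets of isometries, which takes the place of the Bishop--Gromov inequality. Call a finite set $U\subset\Isom(X)$ \emph{$D$-small} if there are two points $p,x\in X$ with $d(p,sx)\le D$ for all $s\in U$, and put
$$h(U):=\lim_{k\to\infty}\frac1k\ln\#(UU^{-1})^k=\inf_{k\ge1}\frac1k\ln\#(UU^{-1})^k .$$

\begin{theorem}\label{intro:shrinking}
For every $n\ge1$ there is a constant $C_n$ with the following property. Let $X$ be a complete CAT(0) space of dimension at most $n$, let $U\subset\Isom(X)$ be $D$-small, and let $\nu$ be a probability measure on $U$. For every $\lambda\in\,]0,\frac12]$ there is a $\lambda D$-small subset $U'\subset U$ with
$$\nu(U')\ge\lambda^{C_n(1+h(U))}.$$
\end{theorem}

The points which witness the smallness of $U'$ may be very far from those for $U$. This freedom is what allows us to do without any control on the local geometry of $X$.

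Let us compare with earlier work. The Margulis lemma of Breuillard, Green and Tao \cite{BGT} holds in general metric spaces, but assumes a packing bound. It has been applied to hyperbolic spaces with bounded packing by Breuillard and Fujiwara \cite{BF} and by Cavallucci and Sambusetti \cite{CS}. The constants in \cite{BCGS1} depend on $\delta$, $H$ and $D$, or on an auxiliary action on a hyperbolic space with translation lengths bounded below.

The first step towards Theorem \ref{intro:shrinking} is Theorem \ref{speed}, which compares the minimal displacement of a random walk with its asymptotic displacement. Comparisons of this type are studied in \cite{BF} for hyperbolic, symmetric and Euclidean spaces; see also \cite{FT}. For finite-dimensional CAT(0) spaces the closest results we know are qualitative. Izeki and Karlsson \cite{IK} treat groups of subexponential growth. Hou, Izeki, Ji, Karlsson and Wu (\cite{HIJKW}, Proposition 6.1) obtain almost fixed points when the asymptotic joint displacement vanishes. Our use of exponentially weighted averages of distance functions is inspired by the barycentre method of \cite{BCG}. Other borrowed arguments are credited where they occur.

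Sections \ref{sec:speed} and \ref{sec:shrinking} contain the proof of Theorem \ref{intro:shrinking}. Theorem \ref{intro:margulis} is proved in Section \ref{sec:margulis} and Theorem \ref{intro:finiteness} in Section \ref{sec:finiteness}. Section \ref{sec:examples} discusses the hypotheses, and Section \ref{sec:appendices} states the classical results that we quote.

\begin{notation}
Throughout, $X$ is a complete CAT(0) space of dimension at most $n$, and $B(x,R)$ is the open ball. By an \emph{abelian subgroup} we always mean a finitely generated one, and by a \emph{coset} a left coset. An element $g$ \emph{commensurates} a subgroup $A$ if $A\cap gAg^{-1}$ has finite index in both $A$ and $gAg^{-1}$.
\end{notation}

\section{Bounding the displacement of a slow random walk}\label{sec:speed}

\emph{We show that a random walk by isometries which is very unlikely to travel fast has small steps, when seen from a suitable base point. Otherwise we shall build in $X$ an almost regular Euclidean simplex of dimension $n+1$.}

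\subsection{Main tools}

The dimension enters through Jung's inequality.

\begin{theorem}[\cite{CL}, Theorem 1.3]\label{jung}
Every finite subset $P\subset X$ lies in a closed ball of radius $\sqrt{\frac{n}{2(n+1)}}\,\diam(P)$.
\end{theorem}

The \emph{barycentre} $q$ of points $p_0,\dots,p_k\in X$ is the minimiser of $\sum_m d(\cdot,p_m)^2$. It satisfies $f(q)\le\max_m f(p_m)$ for every continuous convex function $f$, and (see \cite{St})
\begin{equation}\label{variance}
\sum_{m=0}^k d(z,p_m)^2\ \ge\ \sum_{m=0}^k d(q,p_m)^2+(k+1)\,d(z,q)^2\qquad\text{for all } z\in X.
\end{equation}

\begin{lemma}\label{simplex}
Let $L>0$, $\eta\ge0$ and $p_0,\dots,p_{n+1}\in X$. Let $q_k$ be the barycentre of $p_0,\dots,p_k$. Suppose that, for $0\le m\le k\le n$,
$$d(q_k,p_{k+1})^2=\frac{k+2}{2k+2}L^2,\qquad d(p_m,p_{k+1})^2\le d(p_m,q_k)^2+d(q_k,p_{k+1})^2+\eta L^2 .$$
Then $\eta\ge\dfrac1{n(n+1)(n+2)}$.
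\end{lemma}

\begin{proof}
Rescale so that $L=1$, and put $V_k:=\sum_{m\le k}d(q_k,p_m)^2$. By \eqref{variance}, the Cauchy--Schwarz inequality and the triangle inequality,
$$V_{k+1}\ge V_k+(k+1)\,d(q_{k+1},q_k)^2+d(q_{k+1},p_{k+1})^2\ge V_k+\frac{k+1}{k+2}\,d(q_k,p_{k+1})^2 .$$
The last term equals $\frac12$, so $V_k\ge k/2$.

We claim that $\diam\{p_0,\dots,p_k\}^2\le1+k\eta$. This is clear for $k=0$. If it holds for $k$, then \eqref{variance} with $z=p_m$ gives $(k+1)\,d(p_m,q_k)^2\le k(1+k\eta)-k/2$. Therefore
$$d(p_m,p_{k+1})^2\le\frac{k}{2k+2}+k\eta+\frac{k+2}{2k+2}+\eta=1+(k+1)\eta,$$
which proves the claim. Theorem \ref{jung} now yields
$$\frac{n+1}{2(n+2)}\le\frac{V_{n+1}}{n+2}\le\frac{n}{2(n+1)}\big(1+(n+1)\eta\big),$$
and the lemma follows.
\end{proof}

\subsection{An upper bound for the minimal displacement}

Let $\mu$ be a finitely supported symmetric probability measure on $\Isom(X)$, and let $a>0$. The sequence $k\mapsto\ln\int e^{a\,d(x,gx)}\,d\mu^{*k}(g)$ is subadditive, so we may define
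\begin{equation}\label{Lambda}
\Lambda_\mu(a):=\lim_{k\to\infty}\frac1k\ln\int e^{a\,d(x,gx)}\,d\mu^{*k}(g)=\inf_{k\ge1}\frac1k\ln\int e^{a\,d(x,gx)}\,d\mu^{*k}(g).
\end{equation}
By the triangle inequality this number is independent of $x$.

\begin{theorem}\label{speed}
There is a constant $A_n\ge1$, depending only on $n$, such that, if $\Lambda_\mu(a)<1$, then some point $y\in X$ satisfies
$$\int d(y,gy)\,d\mu(g)\le \frac{A_n}{a}\,.$$
\end{theorem}

\begin{proof}
Rescale the metric so that $a=1$. Let $Q\ge2$ be a large number, to be chosen in terms of $n$ only. Put
$$a_j:=Q^{-j}\quad(0\le j\le n+1),\qquad L:=Q^{n+1},$$
so that $a_jL\ge1$ for all these $j$.

\medskip
\noindent\emph{Step 1: choice of $y$.} For $0\le j\le n$ define a symmetric probability measure $\mu_j$ and a function $u_j$ on $X\times X$ by
$$\mu_j:=(1-e^{-(j+1)})\sum_{k\ge0}e^{-(j+1)k}\mu^{*k},\qquad u_j(p,p'):=\ln\int e^{a_j\,d(p,gp')}\,d\mu_j(g).$$
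The function $u_j$ is finite because $\Lambda_\mu(1)<1$. It is non-negative, symmetric, and $a_j$-Lipschitz in each variable. It is convex on $X\times X$, by convexity of the distance and H\"older's inequality.

Let $u:=u_0+\dots+u_n$, and choose $y$ with $u(y,y)\le\inf_p u(p,p)+1$. Set
$$v_j(p):=u_j(p,y)-u_j(y,y).$$
This function is convex and $a_j$-Lipschitz, and vanishes at $y$. If $w$ is the midpoint of $[p,y]$, then $(w,w)$ is the midpoint of $(p,y)$ and $(y,p)$. Hence $u(p,y)\ge u(w,w)\ge u(y,y)-1$, that is,
\begin{equation}\label{almostmin}
v_0(p)+\dots+v_n(p)\ge-1\qquad\text{for all }p\in X.
\end{equation}
Since $\mu$ is symmetric and $\mu^{*k}*\mu_i\le e^{(i+1)k}\mu_i$, we have
$$\int e^{u_i(gy,y)}\,d\mu^{*k}(g)=\int e^{a_i d(y,gy)}\,d(\mu^{*k}*\mu_i)(g)\le e^{(i+1)k}\,e^{u_i(y,y)}.$$
Summing over $k$ gives
\begin{equation}\label{invariance}
\int e^{v_i(gy)}\,d\mu_j(g)\le\sum_{k\ge0}e^{-k}<2\qquad\text{whenever } i<j.
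\end{equation}

It suffices to show that $u_j(y,y)\le L^2$ for some $j$. Indeed $\mu_j\ge e^{-(n+2)}\mu$, so Jensen's inequality then gives
$$\int d(y,gy)\,d\mu(g)\le e^{n+2}Q^nL^2=:A_n.$$
Assume from now on that $u_j(y,y)>L^2$ for all $j$.

\medskip
\noindent\emph{Step 2: the induction.} We construct points $p_0=y,p_1,\dots,p_{n+1}$ which contradict Lemma \ref{simplex}. For $0\le k\le n$, writing $j:=n-k$, we maintain the conditions
\begin{equation}\label{induction}
d(y,p_m)\le kL,\qquad v_i(p_m)\le k\,a_{j+1}L\qquad\text{for all } m\le k \text{ and } i\le j.
\end{equation}
They hold for $k=0$. Suppose that they hold for some $k\le n$, and let $q=q_k$ be the barycentre of $p_0,\dots,p_k$. By convexity, $q$ satisfies the same inequalities as the $p_m$.

For $i>j$ the Lipschitz bound gives $v_i(q)\le a_ikL\le n\,a_{j+1}L$. So $v_i(q)\le n\,a_{j+1}L$ for all $i\ne j$. By \eqref{almostmin} we get $v_j(q)\ge-(n^2+1)\,a_{j+1}L$, and consequently
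\begin{equation}\label{flat}
v_j(p_m)-v_j(q)\le(n^2+n+1)\,a_{j+1}L\qquad(m\le k).
\end{equation}

\medskip
\noindent\emph{Step 3: a new direction.} Put $B:=n^2+n+1+\ln(2n+2)$. We claim that there is a point $z=gy$ such that
\begin{itemize}
\item[(a)] $d(p_m,z)\le d(q,z)+BL/Q$ for all $m\le k$;
\item[(b)] $d(q,z)\ge L$;
\item[(c)] $v_i(z)\le a_j\,d(q,z)$ for all $i<j$.
\end{itemize}
Choose $g$ at random according to the probability measure
$$d\sigma(g):=e^{a_jd(q,gy)-u_j(q,y)}\,d\mu_j(g).$$
We have
$$\int e^{a_j(d(p_m,gy)-d(q,gy))}\,d\sigma(g)=e^{v_j(p_m)-v_j(q)}.$$
Note that $a_jBL/Q=B\,a_{j+1}L$ and $a_{j+1}L\ge1$. By \eqref{flat} and Markov's inequality, (a) fails for a given $m$ with probability at most $1/(2n+2)$. So (a) fails with probability at most $\frac12$.

By the definition of $\sigma$, (b) fails with probability at most $e^{L-u_j(q,y)}$. Where (c) fails for a given $i$, the density of $\sigma$ is at most $e^{v_i(gy)-u_j(q,y)}$. By \eqref{invariance} this event has probability at most $2e^{-u_j(q,y)}$.

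Finally $u_j(q,y)\ge L^2-nL$. So the probability that (b) or (c) fails is at most $(e^L+2n)\,e^{nL-L^2}$, which is less than $\frac12$ for $Q$ large. This proves the claim.

\medskip
\noindent\emph{Step 4: a new vertex.} Put $t:=L\sqrt{\frac{k+2}{2k+2}}\le L$ and $T:=d(q,z)$. By (b), there is a point $p_{k+1}\in[q,z]$ at distance $t$ from $q$. Then $d(y,p_{k+1})\le(k+1)L$. For $i<j$, convexity and (c) give
$$v_i(p_{k+1})\le\Big(1-\frac tT\Big)v_i(q)+\frac tT\,v_i(z)\le k\,a_{j+1}L+a_jt\le(k+1)\,a_jL .$$
So \eqref{induction} holds for $k+1$, if $k<n$.

Take $Q\ge B$ and put $\xi:=BL/Q\le L$. By the CAT(0) inequality and (a), for $m\le k$,
\begin{align*}
d(p_m,p_{k+1})^2&\le\Big(1-\frac tT\Big)d(p_m,q)^2+\frac tT(T+\xi)^2-t(T-t)\\
&\le d(p_m,q)^2+t^2+2t\xi+\xi^2\\
&\le d(p_m,q)^2+t^2+\frac{3B}{Q}L^2 .
\end{align*}
Thus $p_0,\dots,p_{n+1}$ satisfy the hypotheses of Lemma \ref{simplex} with $\eta=3B/Q$. This is absurd if $Q>3B\,n(n+1)(n+2)$.
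\end{proof}

\section{Shrinking finite sets of isometries}\label{sec:shrinking}

\emph{Theorem \ref{intro:shrinking} follows from a dichotomy. If a certain random walk is slow, Theorem \ref{speed} provides a better base point. If it is fast, the growth bound forces many trajectories to head for the same distant point, and we move a base point in that direction.}

\begin{prop}\label{onestep}
There are constants $\kappa\in[\frac12,1[$ and $c\ge1$, depending only on $n$, such that the following holds. If $U\subset\Isom(X)$ is $D$-small and $\nu$ is a probability measure on $U$, then some $\kappa D$-small subset $U'\subset U$ satisfies $\nu(U')\ge e^{-c(1+h(U))}$.
\end{prop}

\begin{proof}
We may assume that $D=1$. Fix $p,x$ with $d(p,sx)\le1$ for all $s\in U$. Put
$$a:=4A_n,\qquad\theta:=\frac1{8a},\qquad\kappa:=\sqrt{1-\theta^2}.$$
Let $s_1,t_1,s_2,t_2,\dots$ be independent random elements of law $\nu$. The law $\mu$ of $s_1t_1^{-1}$ is symmetric, and $g_k:=s_1t_1^{-1}\cdots s_kt_k^{-1}$ has law $\mu^{*k}$.

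\medskip
\noindent\emph{First case: $\Lambda_\mu(a)<1$.} By Theorem \ref{speed} there are $y\in X$ and $t\in U$ with $\int d(y,st^{-1}y)\,d\nu(s)\le\frac14$. The set $U':=\{s\in U:d(y,st^{-1}y)\le\frac12\}$ has measure at least $\frac12$. The points $y$ and $t^{-1}y$ show that it is $\frac12$-small.

\medskip
\noindent\emph{Second case: $\Lambda_\mu(a)\ge1$.} For $z\in X$ consider the sets
\begin{align*}
U^+(z)&:=\{s\in U: d(sx,z)\le d(p,z)-\theta\},\\
U^-(z)&:=\{t\in U: d(t^{-1}p,z)\le d(x,z)-\theta\}.
\end{align*}
Each of them is $\kappa$-small. Indeed, suppose that $U^+(z)\neq\emptyset$, and let $p'$ be the projection of $p$ on the closed ball of centre $z$ and radius $d(p,z)-\theta$. This ball is convex and $d(p,p')=\theta$. Hence, for $s\in U^+(z)$,
$$d(p',sx)^2\le d(p,sx)^2-\theta^2\le\kappa^2.$$
In the same way, projecting $x$ gives a point $x'$ with $d(p,tx')=d(t^{-1}p,x')\le\kappa$ for all $t\in U^-(z)$.

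Let $\eta$ be the largest of the numbers $\nu(U^\pm(z))$, $z\in X$. It remains to bound $\eta$ from below.

Fix $k\ge1$. By \eqref{Lambda}, the expectation of $e^{a\,d(p,g_kp)}$ is at least $e^k$. Since $d(p,g_kp)\le2k$ and $4a\theta=\frac12$, we get
$$\Prob\big(d(p,g_kp)\ge4\theta k\big)\ge(e^k-e^{k/2})\,e^{-2ak}\ge e^{-2ak}.$$
So there is an isometry $g$ with
\begin{equation}\label{popular}
d(p,gp)\ge4\theta k\qquad\text{and}\qquad\Prob(g_k=g)\ge\frac{e^{-2ak}}{\#(UU^{-1})^k}\,.
\end{equation}

Consider the random path $x_0,\dots,x_{2k}$ given by $x_{2i}:=g_ip$ and $x_{2i+1}:=g_is_{i+1}x$, where $g_0=1$. Its steps have length at most $1$. Call a step \emph{descending} if it decreases the distance to the fixed point $gp$ by at least $\theta$. If $g_k=g$, this distance decreases in total by at least $4\theta k$. The other steps account for at most $2\theta k$ of the decrease, so at least $2\theta k$ steps are descending.

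The step from $x_{2i}$ is descending exactly when $s_{i+1}\in U^+(g_i^{-1}gp)$. The step from $x_{2i+1}$ is descending exactly when $t_{i+1}\in U^-(s_{i+1}^{-1}g_i^{-1}gp)$. So, conditionally on the past, each step is descending with probability at most $\eta$. Summing over the sets of $\lceil2\theta k\rceil$ steps, we obtain
$$\Prob(g_k=g)\le4^k\eta^{2\theta k}.$$
Comparing with \eqref{popular} and letting $k\to\infty$ gives $4\eta^{2\theta}\ge e^{-2a-h(U)}$. This is the required bound.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{intro:shrinking}]
The quantity $h$ does not increase when we pass to a subset. Apply Proposition \ref{onestep} successively $m:=\lceil\ln\lambda/\ln\kappa\rceil$ times, each time to the normalised restriction of $\nu$. We obtain a $\lambda D$-small set of measure at least $e^{-cm(1+h(U))}$. Since $\lambda\le\frac12$, the ratio $m/\ln(1/\lambda)$ is bounded in terms of $n$.
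\end{proof}

\section{A lower bound for the Margulis constant}\label{sec:margulis}

\emph{We apply Theorem \ref{intro:shrinking} near the first scale at which the groups $\Gamma_\rho(x)$ cease to be virtually abelian. An algebraic argument then turns a small entropy into polynomial growth.}

In this section $\Gamma$ acts admissibly on $X$, and $\Ent(X,\Gamma)\le H$ with $H>0$. The \emph{Margulis constant} of the action is
$$r:=\inf\{\rho>0:\ \Gamma_\rho(x)\text{ is not virtually abelian for some }x\in X\}.$$
Admissibility gives $r>0$. Theorem \ref{intro:margulis} will follow from the inequality $rH>\e_n$, and we may assume that $r<+\infty$. By Proposition \ref{abelian}, the abelian subgroups of $\Gamma$ are free of rank at most $n$. The constant $I_n$ below comes from that proposition.

\subsection{Measures and cosets of abelian subgroups}

\begin{prop}\label{cosets}
Let $x\in X$ and $\rho\ge r$. Every probability measure on $\Sigma_\rho(x)$ gives mass at least
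$$\frac1{I_n}\Big(\frac{r}{4\rho}\Big)^{C_n(1+2H\rho)}$$
to some coset of an abelian subgroup.
\end{prop}

\begin{proof}
The set $U:=\Sigma_\rho(x)$ is $\rho$-small. As $(UU^{-1})^k\subset\Sigma_{2k\rho}(x)$, we have $h(U)\le2H\rho$. Apply Theorem \ref{intro:shrinking} with $\lambda=r/(4\rho)$. We obtain a set $U'$ and points $p',x'$ with $d(p',sx')\le r/4$ for all $s\in U'$.

Fix $s\in U'$. Then $s^{-1}U'\subset\Gamma_{r/2}(x')$. This group is finitely generated and, by definition of $r$, virtually abelian. So it is a union of at most $I_n$ cosets of an abelian subgroup.
\end{proof}

\begin{lemma}\label{commensurate}
Let $A\subset\Gamma$ be abelian of rank $d\ge1$. Let $\beta$ be a finitely supported probability measure on $A$ which gives mass at most $\eta$ to every coset of a subgroup of $A$ of rank less than $d$. Let $s\in\Gamma$. If $\beta*\delta_s*\beta$ gives mass greater than $\eta$ to a coset $gA'$, with $A'$ abelian of rank at most $d$, then $s$ commensurates $A$.
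\end{lemma}

\begin{proof}
We may take $g\in AsA$. By Fubini's theorem there is $b\in A$ such that $\beta\{b'\in A:bsb'\in gA'\}>\eta$. This set lies in one coset of $A\cap A'$, so $A\cap A'$ has rank $d$.

Similarly there is $b'\in A$ such that $\beta\{b\in A:bsb'\in gA'\}>\eta$. This set lies in one coset of $A\cap gA'g^{-1}$, which therefore has rank $d$.

Thus $A$ is commensurable with both $A'$ and $gA'g^{-1}$. Hence $g$ commensurates $A$, and so does $s$.
\end{proof}

\subsection{Reduction to a bounded number of generators}

\begin{lemma}\label{fewgenerators}
If a finite set $\Sigma\subset\Gamma$ generates a group which is not virtually abelian, then so does some subset of $\Sigma$ with at most $(n+1)^2$ elements.
\end{lemma}

\begin{proof}
Suppose not. For $0\le j\le n+1$, let $d_j$ be the largest rank of an abelian subgroup of a group generated by at most $j(n+1)$ elements of $\Sigma$. Then $0=d_0<d_1\le\dots\le d_{n+1}\le n$. So $d_j=d_{j+1}=:d\ge1$ for some $j\le n$.

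Choose $S_0\subset\Sigma$ and $A\subset\langle S_0\rangle$ which realise $d_j$. If $T\subset\Sigma$ has at most $n+1$ elements, then $\langle S_0\cup T\rangle$ is virtually abelian of rank $d$, so it contains $A$ with finite index.

In particular $\langle\Sigma\rangle$ commensurates $A$. It therefore acts on a product $\R^d\times Y$ as in Proposition \ref{abelian} (iii). Each group $\langle S_0\cup T\rangle$ has a finite orbit in $Y$, hence a fixed point. By Helly's theorem (Theorem \ref{helly}), applied to the fixed sets of the elements of $\Sigma$, the group $\langle\Sigma\rangle$ fixes a point $y\in Y$.

So $\langle\Sigma\rangle$ acts properly on $\R^d\times\{y\}$, where $A$ acts cocompactly. Hence $A$ has finite index in $\langle\Sigma\rangle$, a contradiction.
\end{proof}

\subsection{The Margulis lemma}

\begin{proof}[Proof of Theorem \ref{intro:margulis}]
Choose $x$ such that $\Gamma_{2r}(x)$ is not virtually abelian. By Lemma \ref{fewgenerators} there is a symmetric set $S\subset\Sigma_{2r}(x)$ containing $1$, with at most $m:=2(n+1)^2+1$ elements, such that $G:=\langle S\rangle$ is not virtually abelian.

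Put $J:=(2n+1)^{n^2}$. Let $R\ge J+n^2$ be an integer, to be fixed at the end in terms of $n$ only. Set
$$R_d:=10^dR\quad(0\le d\le n+1),\qquad \e_n:=\frac1{4R_{n+1}}\,.$$
Suppose, for a contradiction, that $rH\le\e_n$. We shall prove that
\begin{equation}\label{polynomial}
\#S^R\le R^{c'},\quad\text{where $c'$ depends on $n$ but not on $R$.}
\end{equation}

\medskip
\noindent\emph{Step 1: choice of a rank.} Apply Proposition \ref{cosets} with $\rho=2rR_{n+1}$, so that $2H\rho\le1$. Every probability measure on $S^{R_{n+1}}$ gives mass at least $I_n^{-1}(8R_{n+1})^{-2C_n}>R^{-c}$ to a coset of an abelian subgroup, where $c>0$ depends only on $n$. Intersecting with $G$, we may take this subgroup inside $G$.

Put $\eta_d:=R^{-2^{n+1-d}c}$ and consider the statement
\begin{itemize}
\item[$({\rm P}_d)$] every probability measure on $S^{R_d}$ gives mass greater than $\eta_d$ to some coset of an abelian subgroup of $G$ of rank less than $d$.
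\end{itemize}
We have just proved $({\rm P}_{n+1})$, while $({\rm P}_0)$ is false. Fix $d\in\{0,\dots,n\}$ such that $({\rm P}_{d+1})$ holds and $({\rm P}_d)$ fails. Write $\eta:=\eta_{d+1}$, so that $\eta_d=\eta^2$.

If $d=0$, apply $({\rm P}_1)$ to the uniform measure on $S^R$. It gives $\#S^R<1/\eta$, and \eqref{polynomial} follows. Assume from now on that $d\ge1$.

\medskip
\noindent\emph{Step 2: a commensurated subgroup.} Let $\nu$ be a measure on $S^{R_d}$ for which $({\rm P}_d)$ fails. By $({\rm P}_{d+1})$ we have $\nu(gA)>\eta$ for some abelian $A$ of rank at most $d$ and some $g\in S^{R_d}$. Restrict $\nu$ to $gA$, normalise, and translate by $g^{-1}$. We obtain a probability measure $\beta$ on $A\cap S^{2R_d}$ which gives mass at most $\eta$ to every coset of an abelian subgroup of rank less than $d$.

Replace $A$ by the subgroup generated by the support of $\beta$. Its rank is $d$, since $\beta(A)=1>\eta$. For $s\in S$, the measure $\beta*\delta_s*\beta$ is carried by $S^{R_{d+1}}$. By $({\rm P}_{d+1})$ and Lemma \ref{commensurate}, $s$ commensurates $A$.

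So $G$ commensurates $A$. Proposition \ref{abelian} (iii) gives a homomorphism $\pi:G\to\Isom(\R^d)$ which maps $A$ injectively onto a lattice of translations.

\medskip
\noindent\emph{Step 3: $\pi$ preserves the size of $S^R$ up to the factor $\eta$.} Let $\sigma$ be the uniform measure on $S^R$. By $({\rm P}_{d+1})$, the measure $\sigma*\beta$ gives mass greater than $\eta$ to a coset $g'A'$, with $A'$ abelian of rank at most $d$.

By Fubini's theorem, some coset of $A'$ has $\beta$-mass greater than $\eta$. So $A\cap A'$ has rank $d$, and finite index in $A'$. As $A'$ is torsion-free, $\pi$ is injective on $A'$. By Fubini's theorem again, $\sigma(g'A'b^{-1})>\eta$ for some $b\in A$. The map $\pi$ is injective on $g'A'b^{-1}$, whence
\begin{equation}\label{image}
\#S^R\le\eta^{-1}\,\#\pi(S^R).
\end{equation}

\medskip
\noindent\emph{Step 4: the linear parts form a finite group.} Let $\varrho(g)\in O(d)$ be the linear part of $\pi(g)$. Since $G$ commensurates $A$, the map $\varrho(g)$ preserves the rational span of the lattice $\pi(A)$. So its trace is rational. We claim that the trace of $\varrho(t)$ is an integer for every $t\in S^R$.

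We use an argument of Milnor \cite{Mi}. Let $b$ be in the support of $\beta$, and let $v$ be the translation vector of $\pi(b)$. The $2^k$ products
$$b^{e_0}t\,b^{e_1}t\cdots b^{e_{k-1}}t,\qquad e_i\in\{0,1\},$$
lie in $S^{3kR_d}\subset\Sigma_{6krR_d}(x)$. As $6rHR_d\le\frac{6}{40}<\ln2$, two of them coincide for some $k$. The image of such a product under $\pi$ is $\pi(t)^k$ followed by the translation by $\sum_i e_i\varrho(t)^iv$. Hence $P(\varrho(t))v=0$ for a non-zero polynomial $P$ with coefficients in $\{-1,0,1\}$.

These vectors $v$ span $\R^d$. So $\varrho(t)$ is annihilated by a monic integer polynomial, and its trace is an algebraic integer. The claim follows.

We conclude by Burnside's trace argument. The linear spans of the sets $\varrho(S^k)$ increase strictly until they stabilise. So the span of $\varrho(G)$ has a basis $\varrho(w_1),\dots,\varrho(w_l)$ with $l\le n^2$ and $w_i\in S^{n^2}$. For $g\in S^J$, the matrix $\varrho(g)$ is determined by its inner products with this basis. These are the traces of the $\varrho(w_i^{-1}g)$, which are integers in $[-n,n]$. Hence $\#\varrho(S^J)\le J$. The sets $\varrho(S^k)$ increase strictly until they exhaust $\varrho(G)$, so $\#\varrho(G)\le J$.

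\medskip
\noindent\emph{Step 5: conclusion.} The translations in $\pi(G)$ form an abelian subgroup of index at most $J$, with at most $mJ$ Schreier generators. Every element of $\pi(S^R)$ is a product of at most $R$ of these generators and of one coset representative. So $\#\pi(S^R)\le J(R+1)^{mJ}$. Together with \eqref{image}, this proves \eqref{polynomial}.

Now fix $R$ larger than the threshold $R_*(c')$ of Theorem \ref{shalomtao}. Then $G$ is virtually nilpotent, hence virtually abelian by Proposition \ref{abelian} (i). This contradiction shows that $rH>\e_n$.
\end{proof}

\section{Finiteness results for manifolds}\label{sec:finiteness}

\emph{Theorem \ref{intro:margulis} gives a thick-thin decomposition at the scale of the inverse of the entropy. The volume controls the thick part, and it remains to bound the width of the tubes. The usual metric estimates need a lower curvature bound, so we argue by counting and topology.}

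We shall use the following standard facts about a torsion-free Gromov-hyperbolic group (see \cite{BH}, Chapter III.$\Gamma$.3). Its virtually abelian subgroups are cyclic. Each non-trivial cyclic subgroup lies in a unique maximal cyclic subgroup, which is its commensurator.

\subsection{A bound on the number of short loops}

The next statement is the counterpart of the bound on the number of generators in \cite{BCGS2}, Proposition 4.1. Neither $\delta$ nor the diameter appears in it.

\begin{prop}\label{cardinality}
There is a constant $C'_n$ with the following property. Let a Gromov-hyperbolic group $\Gamma$ act admissibly on $X$ with $\Ent(X,\Gamma)\le H$, where $H>0$. If $\Gamma_\rho(x)$ is not cyclic, then
$$\#\Sigma_\rho(x)\le N(H\rho),\qquad\text{where } N(t):=(2+t)^{C'_n(1+t)}.$$
\end{prop}

\begin{proof}
The group $\Gamma_\rho(x)$ is not virtually abelian, so $\rho\ge r>\e_n/H$. By Proposition \ref{cosets}, every probability measure on $\Sigma_{5\rho}(x)$ gives mass greater than
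$$\eta:=\frac1{2I_n}\Big(\frac{\e_n}{20H\rho}\Big)^{C_n(1+10H\rho)}$$
to a coset of a cyclic subgroup. Apply this to the uniform measure on $\Sigma_\rho(x)$, and translate. We get a cyclic group $A$ and a set $E\subset A\cap\Sigma_{2\rho}(x)$ with $\#E\ge\eta\,\#\Sigma_\rho(x)$.

Suppose that $\#E\ge1/\eta$, and let $\beta$ be the uniform measure on $E$. For $s\in\Sigma_\rho(x)$, the measure $\beta*\delta_s*\beta$ is carried by $\Sigma_{5\rho}(x)$. Lemma \ref{commensurate}, with $d=1$, shows that $s$ commensurates $A$. Then $\Gamma_\rho(x)$ is cyclic, which is excluded.

Hence $\#\Sigma_\rho(x)\le\eta^{-2}$, and this is at most $N(H\rho)$ for a suitable $C'_n$.
\end{proof}

\subsection{The thick-thin decomposition}

Let $M=\Gamma\backslash X$ be as in Theorem \ref{intro:finiteness}, where $X=\widetilde M$. The group $\Gamma$ is torsion-free and hyperbolic, and it is not cyclic since $M$ is closed and aspherical of dimension at least $2$. So it has exponential growth, and we may rescale the metric so that
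$$\Ent(M)=1,\qquad\Vol(M)\le V.$$
Choose $\tau\in[\e_n/4,\e_n/2]$ which is not the translation length of any element of $\Gamma$. For a maximal cyclic subgroup $Z\subset\Gamma$, define
$$\psi_Z(p):=\min_{\gamma\in Z\setminus\{1\}}d(p,\gamma p),\qquad T_Z:=\{\psi_Z<\tau\},\qquad W_Z:=\{\psi_Z=\tau\}.$$
The function $\psi_Z$ is $2$-Lipschitz. By Theorem \ref{intro:margulis}, the sets $\{\psi_Z\le2\tau\}$ are pairwise disjoint. By properness they form a locally finite family. A point is called \emph{thick} if it lies in no $T_Z$. In particular, the points of $W_Z$ are thick.

\begin{lemma}\label{tubes}
Suppose that $T_Z\neq\emptyset$, and let $c$ be an axis of a generator of $Z$. Every geodesic ray issuing orthogonally from $c$ meets $W_Z$ in exactly one point. This point depends continuously on the ray, and the points of the ray which lie in $T_Z$ are those which precede it. Consequently $W_Z$ is path-connected.
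\end{lemma}

\begin{proof}
Let $\gamma\in Z\setminus\{1\}$. Along such a ray, the displacement of $\gamma$ is convex and is minimal at the origin. It is not constant. Otherwise there would be axes of $\gamma$ arbitrarily far from $c$, hence arbitrarily wide flat strips in the Gromov-hyperbolic space $X$. So it tends to infinity, and it is strictly increasing once it exceeds its minimum.

If the translation length of $\gamma$ is less than $\tau$, the displacement therefore crosses the value $\tau$ exactly once, at a time which depends continuously on the ray. There are finitely many such $\gamma$. The other non-trivial elements of $Z$ have displacement greater than $\tau$ everywhere. The required point corresponds to the last of the crossing times.

Finally, the rays are parametrised by $\R\times S^{n-2}$, which is path-connected.
\end{proof}

\begin{lemma}\label{thick}
There is a constant $D_0>0$, depending only on $n$ and $V$, such that:
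\begin{itemize}
\item[(i)] if $x$ is thick, every thick point is at distance at most $D_0$ from $\Gamma x$;
\item[(ii)] if $x$ is thick and $\rho\ge3D_0$, then $\#\Sigma_\rho(x)\le N(\rho)$;
\item[(iii)] if $x\in W_Z$, every point of $W_Z$ is at distance at most $D_0$ from $Zx$.
\end{itemize}
\end{lemma}

\begin{proof}
The set of thick points is path-connected. Indeed, a geodesic between two of them meets finitely many $T_Z$, and can be diverted along the corresponding sets $W_Z$.

A ball of radius $\tau/2$ centred at a thick point embeds in $M$. Since $K\le0$, its volume is at least the volume $v_n$ of the Euclidean ball of radius $\e_n/8$. So the image of the thick set in $M$ contains at most $V/v_n$ points at mutual distances at least $\tau$. Being connected, this image has diameter at most $D_0:=\e_nV/v_n$. This proves (i).

Let $x$ be thick and $\gamma\in\Gamma$. Join $x$ to $\gamma x$ by a chain of thick points with steps at most $D_0$, and approximate them by points of $\Gamma x$ using (i). This shows that $\Sigma_{3D_0}(x)$ generates $\Gamma$. So (ii) follows from Proposition \ref{cardinality}.

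Let $p,p'\in W_Z$, and suppose that $d(p,\gamma p')<\tau$ for some $\gamma\in\Gamma$. At the midpoint of $[p,\gamma p']$, both $\psi_Z$ and $\psi_{\gamma Z\gamma^{-1}}$ are at most $2\tau$. Hence $\gamma Z\gamma^{-1}=Z$, and so $\gamma\in Z$. Thus points of $W_Z$ which are $\tau$-separated in $Z\backslash X$ remain $\tau$-separated in $M$. The argument used for (i) now shows that the connected set $Z\backslash W_Z$ has diameter at most $D_0$ in $Z\backslash X$, which is (iii).
\end{proof}

\subsection{A bound on the width of the tubes}

As in \cite{Gr}, the hypothesis $n\ge4$ serves to exclude very wide tubes. We exploit it through presentations with relations of length three, the device used in \cite{BCGS2} to count fundamental groups.

\begin{prop}\label{width}
There is a constant $D_1$, depending only on $n$ and $V$, such that, with the notation of Lemma \ref{tubes}, every $x\in W_Z$ satisfies $d(x,c)\le D_1$.
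\end{prop}

\begin{proof}
Let $\gamma$ generate $Z$ and put $R:=d(x,c)$. We may assume that $R>3D_0$. The normal exponential map of $c$ is a diffeomorphism. So the cylinder $\mathcal C:=\{p:d(p,c)=R\}$ is diffeomorphic to $\R\times S^{n-2}$, and it is simply connected because $n\ge4$.

Let $P:X\setminus c\to\mathcal C$ be the projection along the rays orthogonal to $c$. It is continuous, open and $Z$-equivariant, and $d(p,P(p))=|d(p,c)-R|$.

By Lemma \ref{thick} (iii), $P$ moves the points of $W_Z$ by at most $D_0$. As $P(W_Z)=\mathcal C$, every point of $\mathcal C$ is at distance at most $2D_0$ from $Zx$. So $\Omega:=P(B(x,3D_0))$ is a path-connected open subset of $\mathcal C$ whose $Z$-translates cover $\mathcal C$. Moreover $\Omega\subset B(x,6D_0)$. By Lemma \ref{thick} (ii), the set
$$F:=\{k\in\Z:\gamma^k\Omega\cap\Omega\ne\emptyset\}$$
has at most $N(12D_0)$ elements.

By Theorem \ref{macbeath}, the group $Z$ has a presentation with generators $\gamma^k$, $k\in F$, and relations of length three. Up to renaming the generators, there are finitely many presentations with at most $N(12D_0)$ generators and relations of length three. When such a presentation defines an infinite cyclic group, it determines the images of its generators in $\Z$ up to a common sign.

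So $F$ belongs to a finite list of sets which depends only on $n$ and $V$. Hence there is an integer $k_0=k_0(n,V)$ such that $F\subset[-k_0,k_0]$ and $1$ is a sum of at most $k_0$ elements of $F$. In particular $d(x,\gamma x)\le12k_0D_0$.

Let $(\chi_k)_{k\in\Z}$ be a smooth partition of unity on $\mathcal C$ subordinate to the cover $(\gamma^k\Omega)_{k\in\Z}$. Put $f:=\sum_kk\chi_k$. On $\gamma^k\Omega$ we have $|f-k|\le k_0$. So $f$ tends to $+\infty$ at one end of $\mathcal C$ and to $-\infty$ at the other.

Let $t\in[0,1]$ be a regular value of $f$. Then $\mathcal L:=f^{-1}(t)$ is a compact hypersurface of $\mathcal C$, and its intersection number modulo $2$ with each line $\R\times\{v\}$ equals $1$. Therefore the inclusion $\mathcal L\to\mathcal C$ is not homotopic to a constant map. On the other hand,
$$\mathcal L\subset\bigcup_{|k|\le k_0+1}\gamma^k\Omega\subset B(x,D_1),\qquad D_1:=6D_0+12k_0(k_0+1)D_0 .$$
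If $R>D_1$, the contractible ball $B(x,D_1)$ misses $c$. The inclusion then factors as $\mathcal L\subset B(x,D_1)\stackrel{P}{\longrightarrow}\mathcal C$, a contradiction.
\end{proof}

\subsection{Topological finiteness}

\begin{proof}[End of the proof of Theorem \ref{intro:finiteness}]
By Lemma \ref{tubes} and Proposition \ref{width}, every point of $X$ is at distance at most $D_1$ from a thick point. Lemma \ref{thick} (i) gives
$$\diam(M)\le D:=D_0+2D_1.$$
So $\Sigma_{3D}(x)$ generates $\Gamma$ for every $x\in X$. By Proposition \ref{cardinality} it has at most $N(3D)$ elements.

Let $\gamma\ne1$ have translation length $\ell$, and take $x$ on an axis of $\gamma$. The powers $\gamma^k$ with $0\le k\le3D/\ell$ lie in $\Sigma_{3D}(x)$, so $\ell\ge3D/N(3D)$. In non-positive curvature the injectivity radius is half the length of the shortest closed geodesic. Hence
$$\inj(M)\ge i_0:=\frac{3D}{2N(3D)}\,.$$
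Since $\Vol(M)\le V$, the finiteness statements follow from Theorem \ref{gpw}.
\end{proof}

\section{Examples and counter-examples}\label{sec:examples}

\emph{We indicate which hypotheses cannot be dropped, and what is left open. Nothing in this section is used in the proofs.}

\subsection{On the hypotheses of Theorem \ref{intro:finiteness}}

\paragraph{The dimension.} The hyperbolic Dehn fillings of a one-cusped hyperbolic $3$-manifold have entropy $2$ and bounded volume, and they have infinitely many fundamental groups \cite{Th}. So the theorem fails for $n=3$.

\paragraph{Hyperbolicity of the fundamental group.} Take the product of a closed hyperbolic surface of arbitrary genus with a small flat torus of dimension $n-2$. It has $K\le0$, entropy $1$ and volume at most $1$.

\paragraph{The sign of the curvature.} Inside a small ball of a closed hyperbolic $n$-manifold, form the connected sum with any number of very small copies of $S^2\times S^{n-2}$. The fundamental group is unchanged, and the volume and the entropy can be kept bounded. The Betti numbers are unbounded.

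\paragraph{Entropy versus curvature.} The hypotheses imply no lower bound on the curvature. For example, smooth the cone metric of a Gromov--Thurston branched cover \cite{GT} in thinner and thinner neighbourhoods of the branching locus. This yields uniformly bi-Lipschitz equivalent metrics of negative curvature with $\min K\to-\infty$.

\subsection{On the hypotheses of Theorems \ref{intro:margulis} and \ref{intro:shrinking}}

The exponent $C_n$ must depend on the dimension. Let $U$ consist of the translations of $\R^n$ by the vectors of an orthonormal basis. Then $U$ is $1$-small and $h(U)=0$, but no subset with two elements is $\frac12$-small. So $C_n\ge\log_2n$.

Admissibility cannot simply be omitted from Theorem \ref{intro:margulis}. The integer Heisenberg group acts properly on the complex hyperbolic plane, with finite entropy, and its generators have arbitrarily small displacement at suitable points.

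Theorem \ref{intro:shrinking} allows torsion and parabolic elements, but the arguments of Section \ref{sec:margulis} do not. We do not know whether Theorem \ref{intro:margulis} holds for all proper actions, with ``virtually nilpotent'' as the conclusion.

\section{Appendices}\label{sec:appendices}

\subsection{About CAT(0) spaces}

\begin{theorem}[\cite{Iv}; see also \cite{Kl}, Proposition 5.3]\label{helly}
In a CAT(0) space of dimension at most $n$, a finite family of convex sets has a common point as soon as every subfamily with at most $n+1$ members has one.
\end{theorem}

\begin{prop}\label{abelian}
Let $\Gamma$ act admissibly on $X$, and let $I_n$ be the largest order of a finite subgroup of ${\rm GL}_n(\Z)$.
\begin{itemize}
\item[(i)] Every finitely generated virtually nilpotent subgroup of $\Gamma$ is virtually abelian.
\item[(ii)] Every finitely generated virtually abelian subgroup of $\Gamma$ contains, with index at most $I_n$, a free abelian group of rank at most $n$.
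\item[(iii)] Let $A\subset G\subset\Gamma$, where $A\simeq\Z^d$ and $G$ commensurates $A$. Then $G$ preserves a closed convex subset of $X$ isometric to a product $\R^d\times Y$, and acts on it by product isometries. The group $A$ acts faithfully on $\R^d$, by a lattice of translations, and fixes a point of $Y$.
\end{itemize}
\end{prop}

\begin{proof}
Assertion (i) follows from \cite{BH}, Theorem II.7.16.

By \cite{BH}, Corollary II.7.2, a subgroup as in (ii) acts properly and cocompactly on a flat, whose dimension is at most $n$. This action is faithful because $\Gamma$ is torsion-free. Bieberbach's theorem gives (ii).

For (iii), the Flat Torus Theorem (\cite{BH}, Theorem II.7.1) provides a $d$-dimensional flat $F$ on which $A$ acts as a lattice of translations. For $g\in G$, the group $A\cap gAg^{-1}$ acts cocompactly on both $F$ and $gF$. So these two flats are at finite Hausdorff distance. The union of all flats at finite Hausdorff distance from $F$ is closed and convex. It splits as $\R^d\times Y$, these flats being the sets $\R^d\times\{y\}$ (\cite{KL}, Section 2.3.3). The group $G$ permutes them, so it acts by product isometries (\cite{BH}, Proposition I.5.3).
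\end{proof}

\subsection{About growth, presentations and topological types}

The first statement is an effective form of Gromov's theorem on polynomial growth.

\begin{theorem}[Shalom--Tao \cite{ST}]\label{shalomtao}
For every $c>0$ there is a computable number $R_*(c)$ with the following property. Let $G$ be generated by a finite symmetric set $S$ containing $1$. If $\#S^R\le R^c$ for one integer $R>R_*(c)$, then $G$ is virtually nilpotent.
\end{theorem}

\begin{theorem}[Macbeath; see \cite{BH}, Theorem I.8.10]\label{macbeath}
Let $G$ act by homeomorphisms on a path-connected, simply connected space. Let $\Omega$ be a path-connected open set whose translates cover the space. Then $G$ has a presentation whose generators are the elements $g$ with $g\Omega\cap\Omega\neq\emptyset$, and whose relations have length three.
\end{theorem}

\begin{theorem}[Grove--Petersen--Wu \cite{GPW}]\label{gpw}
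Given $n\ge4$ and $i_0,V>0$, the closed Riemannian $n$-manifolds with injectivity radius at least $i_0$ and volume at most $V$ fall into finitely many homeomorphism types. If $n\ge5$, they fall into finitely many diffeomorphism types.
\end{theorem}

\end{document}
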